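\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\R{\mathbb R}
\def\p{\partial}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}

\title[Rigidity of homogeneous elastic media]{Rigidity of homogeneous media in the inverse problem for the anisotropic elastic wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that elastic boundary measurements distinguish a homogeneous isotropic solid from every smooth anisotropic perturbation of it, however large. If the fastest wave speed is simple, then thirty plane waves suffice, and the background may be any homogeneous solid whose fastest wave is quasi-longitudinal. The proof extracts masses and moments of domains of influence from the measurements.
\end{abstract}
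\maketitle

\section{Introduction}

Seismic imaging and ultrasonic testing ask for the density and the 21 stiffness components of a solid, given the waves observed at its surface. For isotropic media there is a developed theory \cite{Rachele, SUV}, and the static problem for smooth Lam\'e parameters was solved recently \cite{OpenAI}. In the anisotropic case the available uniqueness results assume piecewise constant coefficients \cite{CNO}, piecewise analytic coefficients with symmetries \cite{HNZ}, or transverse isotropy together with convexity conditions \cite{HUV}. General anisotropic perturbations of a homogeneous isotropic medium have been treated after linearization \cite{LMOSZ}.

To our knowledge, the first nonlinear case has remained open: can a smooth anisotropic inclusion in a homogeneous solid be invisible? For the scalar wave equation it can, since any compactly supported change of coordinates produces one. In elasticity this construction violates the symmetries of the stiffness tensor \cite{MBW, YG}, but that does not exclude other constructions. In this paper we exclude all of them.

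By a {\em medium} we mean a positive function $\rho \in C^\infty(\R^3)$ and a smooth field $C$ of symmetric positive definite linear maps on the space of symmetric $3 \times 3$ matrices. For a general matrix $S$ we set $CS = C(\sym S)$. We study the equation
\begin{equation}\label{wave}
\rho\, \p_t^2 u - \Div(C \nabla u) = 0, \qquad (\nabla u)_{ij} = \p_j u_i.
\end{equation}
The Christoffel matrix is defined by $\Gamma(x,\xi) b = \rho^{-1} (C(b \otimes \xi))\xi$, and $\lambda(x,\xi)$ denotes its largest eigenvalue. As $\sym(b \otimes \xi) = \sym(\xi \otimes b)$, we have
\begin{equation}\label{swap}
b \cdot \Gamma(x,\xi) b = \xi \cdot \Gamma(x,b) \xi.
\end{equation}

We fix a constant medium $(\rho_0, C_0)$, called the background, and mark the objects associated to it by the index $0$. Throughout the paper, $\Omega \subset \R^3$ is a bounded connected open set with smooth boundary, and
\[
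(\rho, C) = (\rho_0, C_0) \quad \text{in } \R^3 \setminus \Omega.
\]
Boundary measurements are modelled by the Dirichlet-to-Neumann map
\[
\Lambda_T : u|_{(0,T) \times \p\Omega} \mapsto (C\nabla u)\nu|_{(0,T) \times \p\Omega},
\]
where $u$ is a smooth solution of (\ref{wave}) in $(0,T) \times \Omega$ that vanishes near $t=0$.

We will refer to the following two conditions.
\begin{itemize}
\item[(A1)] The eigenvalue $\lambda(x,\xi)$ is simple for all $x \in \R^3$ and $\xi \ne 0$.
\item[(A2)] The eigenvector of $\Gamma_0(\xi)$ corresponding to $\lambda_0(\xi)$ is never orthogonal to $\xi$.
\end{itemize}
The first is the usual condition under which the quasi-pressure wave is well defined, see e.g. \cite{HILS}. Both are open conditions, and isotropic media satisfy them. We write $a(\xi)$ for the unit eigenvector in (A2) with $a(\xi) \cdot \xi > 0$.

\subsection{Statement of the results}
For each $\theta \in S^2$ we fix an orthonormal basis of eigenvectors of $\Gamma_0(\theta)$. If $b$ is one of them, with the eigenvalue $c^2$, and $q = \theta/c$, then
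\[
u_0(t,x) = b\, H(t - q \cdot x)
\]
is a plane wave in the background. Here $H$ is the Heaviside function. Let $u \in C(\R; L^2_{\rm loc})$ be the solution of (\ref{wave}) that equals $u_0$ for $t \ll 0$. We say that the medium is {\em invisible} to this wave if
\[
u = u_0 \quad \text{in } (-\infty, T) \times (\R^3 \setminus \overline\Omega) \quad \text{for some } T > \max_{x \in \overline\Omega} q \cdot x.
\]

\begin{theorem}\label{main}
Let the background satisfy (A1) and (A2). There is an open set $\Theta \subset (S^2)^{10}$ of full measure, depending only on the background, with the following property. If $(\theta_1, \dots, \theta_{10}) \in \Theta$, and $(\rho, C)$ satisfies (A1) and is invisible to the three plane waves in each direction $\theta_j$, then
\[
\rho = \rho_0 \quad \text{and} \quad C = C_0.
\]
In particular, this conclusion holds if $(\rho, C)$ satisfies (A1) and $\Lambda_T = \Lambda_{T,0}$ for some $T > \operatorname{diam}(\Omega)/c_*$, where $c_*$ is the smallest wave speed of the background.
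\end{theorem}

\begin{theorem}\label{iso}
Let the background be isotropic and let $(\rho,C)$ be arbitrary. If $\Lambda_T = \Lambda_{T,0}$ for all $T>0$, then $\rho = \rho_0$ and $C = C_0$.
\end{theorem}

There is no gauge freedom in these theorems, and we assume no smallness, convexity or non-trapping. They are rigidity results: we do not prove uniqueness for two inhomogeneous anisotropic media. Nor do we know if (A1) can be dropped when the background is anisotropic.

The proofs, given in Sections \ref{sec_main} and \ref{sec_iso}, build on the version of the boundary control method \cite{Belishev} used by Oksanen \cite{Oksanen} to detect obstacles. There a wave is paired with the constant solution of the equation, and this pairing reveals the volume of a domain of influence. Pairings with harmonic functions were used in \cite{PBK}. In elasticity the rotations are static solutions in every medium. Pairing with them gives also moments of the domains of influence, and these moments remove the coordinate freedom present in the scalar case.

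The closest results for scalar equations are the rigidity theorems of Oksanen, Rakesh and Salo \cite{ORS}, who also use finitely many plane waves and show that these remain exact progressing waves. Lemma \ref{exact} is an elastic version of that step, and its comparison of travel times goes back to Michel \cite{Michel} and Gromov \cite{Gromov}. The energy identity in Lemma \ref{finish} is familiar from size estimates for inclusions \cite{KSS}. The usual difficulty with systems is that the slow waves are not controlled by the fastest travel time. We avoid it by applying causality to the fastest wave only, and by treating the two shear waves with this identity.

\section{Proof of the main theorem}\label{sec_main}

Let us first explain why $\Lambda_T = \Lambda_{T,0}$ implies invisibility. Take a smooth background solution on $(0,T) \times \R^3$ that vanishes near $\overline\Omega$ for small $t$. Replace it inside $\Omega$ by the solution of (\ref{wave}) with the same boundary values. The tractions match on $\p\Omega$, so we obtain the solution of (\ref{wave}) with the same initial data. Hence the two media give the same waves outside $\Omega$. Applying this to plane waves, translated and mollified in time, reduces the last claim of Theorem \ref{main} to the first.

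We will use two standard facts that hold wherever $\lambda$ is simple.
\begin{itemize}
\item[(F1)] The function $\sqrt\lambda$ is the dual norm of a smooth reversible Finsler metric, whose unit speed geodesics are the projections of the Hamiltonian flow of $\lambda/2$ on $\{\lambda = 1\}$. Indeed, $\lambda(x,\cdot)$ is strongly convex, being touched from below at each point by a positive definite quadratic form. See \cite{HILS}, and \cite{BCS} for the properties of geodesics.
\item[(F2)]A null bicharacteristic of $\tau^2 - \lambda(x,\xi)$ is either contained in the wave front set of a solution of (\ref{wave}) or disjoint from it \cite{Dencker}.
\end{itemize}
Finite speed of propagation takes the following form, which does not require (A1).

\begin{lemma}\label{speed}
Let $D$ be a bounded smooth domain, and let $\phi$ be a Lipschitz function on $\overline D$ with $\lambda(x, \nabla\phi) \le 1$ almost everywhere. Let $w$ be a smooth solution of (\ref{wave}) on $[t_0, \infty) \times \overline D$. Suppose that $w = \p_t w = 0$ where $t = t_0 < \phi(x)$, and that $w = 0$ where $x \in \p D$ and $t < \phi(x)$. Then $w = 0$ whenever $t < \phi(x)$.
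\end{lemma}
\begin{proof}
Write $\sigma = C\nabla w$ and $e = (\rho|\p_t w|^2 + \sigma : \nabla w)/2$. Then $\p_t e = \Div(\sigma \p_t w)$, and $|\nabla\phi \cdot \sigma \p_t w| \le e$ by the Cauchy--Schwarz inequality. If $g$ is smooth, nonincreasing, positive on $(-\infty,0)$ and zero on $[0,\infty)$, then
\[
\frac{d}{dt} \int_D g(t-\phi)\, e\, dx = \int_D g'(t-\phi)(e + \nabla\phi \cdot \sigma\p_t w)\, dx \le 0.
\]
The integral on the left vanishes at $t_0$, so $\p_t w = 0$ for $t < \phi$.
\end{proof}

We call $v$ a {\em static solution} if $\Div(C\nabla v) = 0$ in $\R^3$. The rigid motions are static solutions for all media.

\begin{lemma}\label{pairing}
Suppose that the medium is invisible to $u_0 = bH(t - q\cdot x)$. Then $u = u_0$ outside $\Omega$ for all times, and $u = b$ in $\Omega$ for large $t$. If $v$ is a static solution that coincides with an affine function $v_0$ outside $\Omega$, then
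\begin{equation}\label{pair}
\int_\Omega \rho\, u(t) \cdot v\, dx = \int_\Omega \rho_0\, u_0(t) \cdot v_0\, dx, \qquad t \in \R.
\end{equation}
\end{lemma}
\begin{proof}
We mollify $u$ and $u_0$ in time over an interval of length $\epsilon$. By elliptic regularity they become smooth. They have the same Cauchy data on $\p\Omega$ for $t < T - \epsilon$, and vanish in $\Omega$ for $t \ll 0$. Hence their energies in $\Omega$ coincide for $t<T-\epsilon$. Let $t_q = \max_{\overline\Omega} q \cdot x$. For $t_q + \epsilon < t < T - \epsilon$ this energy is zero, so $u$ is a rigid motion in $\Omega$, and its boundary values give $u = b$. Letting $\epsilon \to 0$, we get $u = u_0$ on $(t_q, T) \times \R^3$. This equality persists for later times, since $u_0$ solves (\ref{wave}) for $t > t_q$.

For the mollified wave, integration by parts gives
\[
\p_t^2 \int_\Omega \rho\, u \cdot v\, dx = \int_{\p\Omega} \big( (C\nabla u)\nu \cdot v - u \cdot (C\nabla v)\nu \big)\, dS.
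\]
The right-hand side is the same for the background, and (\ref{pair}) follows by integrating from $t \ll 0$.
\end{proof}

By Lemma \ref{pairing}, $\p_t u$ is compactly supported in time, locally in $x$. Thus $U(s,x) = \int e^{-st} \p_t u(t,x)\, dt$ is entire in $s$, and
\begin{equation}\label{laplace}
\Div(C\nabla U) = s^2 \rho\, U, \qquad U = b\, e^{-s q\cdot x} \ \text{ outside } \Omega.
\end{equation}
In particular $U$ is smooth in $x$, and $-\p_s U|_{s=0}$ is a static solution that equals $(b \otimes q)x$ outside $\Omega$.

Next we show that the fastest plane wave keeps its profile and polarization.

\begin{lemma}\label{exact}
Assume (A1). Let $\lambda_0(p) = 1$ and $a = a(p)$, and suppose that the medium is invisible to $aH(t - p\cdot x)$. Then $u = aH(t - \phi(x))$, where $\phi$ is smooth, $\phi = p\cdot x$ outside $\Omega$, and
\begin{equation}\label{eik}
\Gamma(x,\nabla\phi) a = a, \qquad \Div(C(a \otimes \nabla\phi)) = 0.
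\end{equation}
\end{lemma}
\begin{proof}
Choose $t_0$ so that $p \cdot x > t_0 + 1$ on $\overline\Omega$, and let $\Pi$ be the plane $p \cdot x = t_0$. Let $d$ be the Finsler distance given by (F1). We set $\phi(x) = t_0 + d(x,\Pi)$ in the half-space $p\cdot x \ge t_0$. Then $\phi$ is Lipschitz and $\lambda(x,\nabla\phi) \le 1$ almost everywhere.

Let $x \notin \overline\Omega$ be in the open half-space. A shortest geodesic from $\Pi$ to $x$ starts with a unit covector conormal to $\Pi$, that is, with $p$. Parametrize it by $t \in [t_0, \phi(x)]$. It lifts to a null bicharacteristic that lies in the wave front set of $u_0$ for $t$ near $t_0$, when $u = u_0$. By (F2), $u$ is singular at $(\phi(x), x)$. But outside $\overline\Omega$ it is singular only on $t = p\cdot x$. Thus $\phi(x) = p\cdot x$. By continuity this holds also on $\p\Omega$, and we extend $\phi$ by $p \cdot x$ to $\R^3$.

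We apply Lemma \ref{speed} in $\Omega$ to time mollifications of $u$, and see that $u = 0$ for $t < \phi$. By Lemma \ref{pairing}, $a - u$ vanishes in $\Omega$ for large $t$, and it vanishes on $\p\Omega$ for $t > \phi$. The same argument backwards in time gives $u = a$ for $t > \phi$. As $u$ is locally square integrable, $u = aH(t-\phi)$. Hence $U = a e^{-s\phi}$, so $\phi$ is smooth. Comparing the powers of $s$ in (\ref{laplace}) gives (\ref{eik}).
\end{proof}

Taking $v = a$ in (\ref{pair}), we obtain the mass of the domain of influence,
\begin{equation}\label{mass}
\int_{\Omega \cap \{\phi \le t\}} \rho\, dx = \int_{\Omega \cap \{p\cdot x \le t\}} \rho_0\, dx, \qquad t \in \R.
\end{equation}

Let us now choose the directions. Write $a_j = a(\theta_j)$ and $p_j = \lambda_0(\theta_j)^{-1/2}\theta_j$. We define $\Theta$ by the following conditions.
\begin{itemize}
\item[(G1)] $a_j \cdot a_k \ne 0$ for all $j$ and $k$.
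\item[(G2)] No nonzero homogeneous cubic polynomial vanishes at all $\theta_j$.
\item[(G3)] The matrices $\sym(a_j \otimes p_j)$ span the symmetric matrices.
\item[(G4)] If a matrix $M$ satisfies $M\theta \times a(\theta) = 0$ for $\theta = \theta_1, \dots, \theta_{10}$, then it does so for all $\theta \in S^2$.
\end{itemize}
By (A1), the function $a$ is real-analytic. Each condition therefore says that a certain real-analytic function on $(S^2)^{10}$ is nonzero. Each of them can also be satisfied. For (G1) we take equal directions. For (G2) and (G4) we use the fact that the cubics and the matrices form spaces of dimensions 10 and 9. For (G3), suppose that $N \neq 0$ is symmetric and $a(\theta) \cdot N\theta = 0$ for all $\theta$. Taking for $\theta$ an eigenvector of $N$ with a nonzero eigenvalue contradicts (A2). Thus $\Theta$ is open and of full measure. Note that (G2) implies the same property for quadratic and linear polynomials.

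In the rest of this section we assume the hypotheses of Theorem \ref{main}, and write $\phi_j$ for the function that Lemma \ref{exact} associates to $p_j$.

\begin{lemma}\label{moments}
There is a smooth map $F : \R^3 \to \R^3$, equal to the identity outside $\Omega$, such that $\phi_j = p_j \cdot F$ for all $j$. The matrix
\[
M_0 = \int_\Omega \rho\, (F - x) \otimes F\, dx
\]
satisfies $M_0\theta \times a(\theta) = 0$ for all $\theta \in S^2$, and $2 \tr M_0 = \int_\Omega \rho |F - x|^2 dx$.
\end{lemma}
\begin{proof}
The matrices $b \otimes q$ of the thirty waves span all $3\times3$ matrices. Hence, by the remark after (\ref{laplace}), for every matrix $S$ there is a static solution $v_S$ that equals $Sx$ outside $\Omega$. It is unique, because a compactly supported static solution has zero strain. Apply $\int e^{-st}\p_t(\cdot)\,dt$ to (\ref{pair}) and differentiate at $s=0$. By linearity,
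\begin{equation}\label{gram}
\int_\Omega \rho\, v_S \cdot v_{S'}\, dx = \int_\Omega \rho_0\, Sx \cdot S'x\, dx \quad \text{for all } S, S'.
\end{equation}
We know two families of these solutions: $v_S = a_j\phi_j$ if $S = a_j \otimes p_j$, and $v_S = \omega \times x$ if $Sx = \omega \times x$.

Pairing the first family with itself and using (G1), we get
\[
\int_\Omega \rho\, \phi_j \phi_k\, dx = \int_\Omega \rho_0 (p_j \cdot x)(p_k \cdot x)\, dx.
\]
Thus every linear relation between the vectors $p_j$ holds also between the functions $\phi_j$. This gives the map $F$, and
\begin{equation}\label{second}
\int_\Omega \rho\, F \otimes F\, dx = \int_\Omega \rho_0\, x \otimes x\, dx.
\end{equation}
Pairing the second family with itself, and summing over three orthonormal vectors $\omega$, we get $\int_\Omega \rho|x|^2 = \int_\Omega \rho_0 |x|^2 = \int_\Omega \rho |F|^2$. The formula for the trace follows. Finally, the mixed pairing and (\ref{second}) give
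\[
\int_\Omega \rho\,(p_j \cdot F)\, a_j \cdot (\omega \times x)\, dx = \int_\Omega \rho\,(p_j \cdot F)\, a_j \cdot (\omega \times F)\, dx
\]
for all $\omega$. This means that $M_0 p_j \times a_j = 0$, and we conclude by (G4).
\end{proof}

\begin{lemma}\label{identity}
The map $F$ is the identity.
\end{lemma}
\begin{proof}
Suppose that it is not. Then $M_0 \ne 0$, and $M_0\theta = m(\theta) a(\theta)$ with a continuous function $m$. As $M_0 \theta \neq 0$ on a dense set, $a$ takes its values in the range of $M_0$. By (A2) these values do not lie in a plane, so $M_0$ is invertible and $m$ does not vanish. Since $\tr M_0 > 0$, it follows that $\theta \cdot M_0\theta > 0$ on $S^2$.

We have $\Gamma_0(\xi)M_0\xi = \lambda_0(\xi)M_0\xi$. The left-hand side is a cubic polynomial, and the components of $M_0\xi$ are independent linear forms. Therefore $\lambda_0(\xi) = \xi \cdot Q_0\xi$ with a symmetric matrix $Q_0$. By Lemma \ref{ellipsoid} in the appendix, $M_0$ is symmetric and commutes with $R = M_0^{-1}Q_0M_0^{-1}$.

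Let $G = (\nabla F)^t$, so that $\nabla\phi_j = Gp_j$. By (\ref{eik}), the homogeneous cubic identity
\[
\Gamma(x, G\xi) M_0\xi = \lambda_0(\xi) M_0 \xi
\]
holds for $\xi = p_j$, and by (G2) it holds for all $\xi$. In particular $G$ is invertible. Setting $M = M_0G^{-1}$ and $Q = M^tRM$, we have
\[
\Gamma(x,\eta)M\eta = (\eta \cdot Q\eta) M\eta, \qquad x, \eta \in \R^3.
\]
The eigenvalue $\eta \cdot Q\eta$ equals $\lambda(x,\eta)$ for $x \notin \Omega$. By (A1) and connectedness it does so everywhere.

Consider the nonempty open set of points $x$ where $M + M^t > 0$. By Lemma \ref{ellipsoid}, $M$ is symmetric on this set. As $M$ is always invertible, the set is also closed, so it is all of $\R^3$. The same lemma shows that $M$ commutes with $Q = MRM$, and hence with $R$. Consequently the compactly supported vector field $Z = M_0^{-1}(F - x)$ has the symmetric derivative
\[
\nabla Z = M^{-1} - M_0^{-1},
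\]
which commutes with $R$. If $R$ is not scalar, we choose orthonormal coordinates in which $R$ is diagonal and $R_{11} \ne R_{22}$. Then $\p_1 Z_2 = 0$. If $R$ is scalar, then $M$ and $M_0$ are scalar by the last claim of Lemma \ref{ellipsoid}, and again $\p_1 Z_2 = 0$. Compact support gives $Z_2 = 0$. Then $\p_2 Z_k = \p_k Z_2 = 0$ for all $k$, whence $Z = 0$. This is a contradiction.
\end{proof}

So far the shear waves have been used only through (\ref{gram}). The next step shows that they are not perturbed at all.

\begin{lemma}\label{finish}
If $\phi_j = p_j \cdot x$ for all $j$, then $\rho = \rho_0$ and $C = C_0$.
\end{lemma}
\begin{proof}
By (\ref{eik}) and (G3), $\Div(CS) = 0$ for every constant matrix $S$. As $C - C_0$ is compactly supported, this gives
\begin{equation}\label{divfree}
\int (C - C_0)S : \nabla v\, dx = 0 \quad \text{for all } v \in C^\infty(\R^3;\R^3).
\end{equation}
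Let $(b,q)$ be one of the thirty waves, with $q$ parallel to $\theta_j$. Let $U$ be the solution of (\ref{laplace}) with $s=1$, and write $U_0 = be^{-q\cdot x}$ and $w = U - U_0$. Consider the positive form
\[
B(u,v) = \int_\Omega (C\nabla u : \nabla v + \rho\, u \cdot v)\, dx.
\]
The functions $U$ and $U_0$ have the same Cauchy data on $\p\Omega$. Hence $B(U,w) = 0$ and $B(U,U_0) = B_0(U_0,U_0)$. With $S = b\otimes q$ it follows that
\[
B(w,w) = (B - B_0)(U_0,U_0) = \int e^{-2q\cdot x}\big( (C - C_0)S : S + \rho - \rho_0 \big)\, dx.
\]
The stiffness term vanishes by (\ref{divfree}) with $v = be^{-2q\cdot x}$. The density term vanishes by (\ref{mass}) with $p = p_j$, since $q \cdot x$ is a multiple of $\phi_j$. Thus $U = U_0$, and (\ref{laplace}) becomes $\Gamma(x,q)b = b$.

This holds for three independent polarizations, so $\Gamma(x,\theta_j) = \Gamma_0(\theta_j)$. By (G2), $\Gamma = \Gamma_0$. The symmetric bilinear form $K$ defined by $C/\rho - C_0/\rho_0$ therefore satisfies $K(S,S) = 0$ for all $S = \sym(b\otimes\xi)$. These matrices include $\xi \otimes \xi$ and $\xi\otimes\xi - \eta\otimes\eta$. Hence $K(\xi\otimes\xi, \eta\otimes\eta) = 0$ for all $\xi$ and $\eta$, and $K = 0$. We have shown that $C = \rho C_0/\rho_0$. Choosing $S$ with $C_0S = I$ in $\Div(CS) = 0$ gives $\nabla\rho = 0$.
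\end{proof}

Lemmas \ref{moments}, \ref{identity} and \ref{finish} together prove Theorem \ref{main}.

\section{Isotropic backgrounds}\label{sec_iso}

To prove Theorem \ref{iso} it is enough to show that (A1) holds. By scaling we may assume that $\rho_0 = 1$ and that the pressure wave speed of the background is 1.

\subsection{Transfer of pressure waves}
Let $A = -\rho^{-1}\Div C\nabla$, a nonnegative self-adjoint operator on $L^2(\rho\, dx)$. We write
\[
E(t) = \cos(t\sqrt A), \qquad e(t) = \cos(t\sqrt{-\Delta}),
\]
where $\Delta$ is the scalar Laplacian. Let $\dot H^1$ be the completion of $C_0^\infty(\R^3)$ in the norm $\|\nabla\varphi\|_{L^2}$. The field $\nabla e(t) g$ is a background solution. By the gluing argument in Section \ref{sec_main}, we have
\[
(E(t)\nabla g, \nabla g')_{L^2(\rho dx)} = (\nabla e(t)g, \nabla g')_{L^2}, \qquad g, g' \in C_0^\infty(\R^3\setminus\overline\Omega).
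\]
As $2E(t)E(s) = E(t+s) + E(t-s)$, and likewise for $e$, the rule
\[
W\Big(\sum_k e(t_k)g_k\Big) = \sum_k E(t_k)\nabla g_k
\]
preserves inner products. This is a form of the Blagove\v{s}\v{c}enski\u{\i} identity, see \cite{Oksanen}. By Lemma \ref{control} in the appendix, $W$ extends to an isometry $\dot H^1 \to L^2(\rho\, dx)$, and $We(t) = E(t)W$. For $\varphi \in C_0^\infty(\R^3)$ it follows that $W\varphi$ is smooth and
\begin{equation}\label{inter}
AW\varphi = -W\Delta\varphi.
\end{equation}
Moreover,
\begin{equation}\label{momentum}
\int \rho\, W\varphi\, dx = 0, \qquad \varphi \in C_0^\infty(\R^3).
\end{equation}
Indeed, pairing with the constant solutions gives $\int\rho E(t)\nabla g\, dx = \int \nabla g\, dx = 0$. The approximations given by Lemma \ref{control} involve bounded times, so their images are supported in a fixed ball, and we can pass to the limit.

Let $r \ge 0$ be the smallest number such that
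\begin{equation}\label{known}
W\varphi = \nabla\varphi \quad \text{for all } \varphi \in C_0^\infty(\{|x| > r\}).
\end{equation}
The isometry property and (\ref{inter}) imply that $\rho = 1$ and $\Gamma(x,\xi)\xi = |\xi|^2\xi$ for $|x| \ge r$. At these points $\lambda = |\xi|^2$, and this eigenvalue is simple. To see this, let $\xi$ and $b$ be orthonormal and let $\eta_\pm = (\xi\pm b)/\sqrt2$. The matrices $\eta_\pm\otimes\eta_\pm$ are linearly independent unit vectors in the inner product given by $C$. Half of their difference is $\sym(b\otimes\xi)$, so $b \cdot \Gamma(x,\xi)b < 1$.

Thus (A1) follows if $r=0$. Suppose that $r>0$, and let $|x_0| = r$. We will show that $W\varphi = \nabla\varphi$ for all $\varphi$ supported near $x_0$. By compactness of the sphere and a partition of unity, this contradicts the minimality of $r$.

\subsection{Probing with domains of influence}
The eigenvalue $\lambda$ is simple near $x_0$. Let $d$ be the local Finsler distance. Distinct points close to $x_0$ are joined by a unique shortest geodesic, which depends smoothly on them. We claim that
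\begin{equation}\label{dist}
d(o,o') = |o - o'| \quad \text{for $o, o'$ near $x_0$ with } |o|, |o'| > r.
\end{equation}
Let $o \neq o'$ and $u = E(t)\nabla\delta_o$. For small $t$ we have $u = \nabla e(t)\delta_o$. By (F2), the wave front set of $u$ contains a covector with $\tau^2 = |\xi|^2$ over the point $(d(o,o'), o')$. The kernel of the principal symbol of (\ref{wave}) at this covector is spanned by $\xi$. Hence the system consisting of (\ref{wave}) and the divergence has an injective symbol there, and $\Div u$ is singular at $(d(o,o'),o')$. On the other hand, (\ref{known}) and the properties of $W$ give $\Div u = \Delta e(t)\delta_o$ for $|x| > r$. This is singular only where $|t| = |x - o|$, and (\ref{dist}) follows.

Let $z\ne0$ be a short vector orthogonal to $x_0$. We choose small balls $O$ and $D$, centered at $x_0 + z$ and $x_0$. Then for $o \in O$ and $y \in D$ both $o$ and $o' = 2y - o$ lie in $\{|x|>r\}$. Let $\varphi$ be supported in the ball $B(y,\epsilon)$, with $\epsilon$ small. We approximate $\varphi$ by Lemma \ref{control}, and apply Lemma \ref{speed} with $\phi$ equal to a truncation of $d(o,\cdot) - \epsilon$. Doing the same with $o'$, we obtain
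\[
\supp W\varphi \subset \{x;\ d(o,x) \le |o-y| + 2\epsilon,\ d(o',x) \le |o'-y| + 2\epsilon\}.
\]
By (\ref{dist}), these sets shrink, as $\epsilon\to0$, to the midpoint $\Psi(y)$ of the geodesic from $o$ to $o'$. Since $W$ is injective, $\Psi(y)$ does not depend on $o$. The map $\Psi$ is smooth, it is the identity where $|y| \ge r$, and
\[
d(o,\Psi(y)) = |o - y|, \qquad o \in O.
\]
Choose three points $o \in O$ with linearly independent vectors $o - x_0$. Differentiating the last identity shows that $\nabla\Psi(x_0)$ is invertible. After shrinking $D$, the map $\Psi$ is a diffeomorphism onto its image.

By a partition of unity, $\supp W\varphi \subset \Psi(\supp\varphi)$ for $\varphi \in C_0^\infty(D)$. Thus $\varphi \mapsto (W\varphi)\circ\Psi$ does not increase supports, and by Peetre's theorem \cite{Peetre} it is locally a differential operator. As it is bounded from $\dot H^1$ to $L^2$, its order is at most one:
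\[
(W\varphi)\circ\Psi = P\nabla\varphi + m\varphi,
\]
with a smooth matrix $P$ and a smooth vector $m$. By (\ref{known}), $P = I$ and $\nabla\Psi = I$ at $x_0$.

\subsection{Identification of the transfer}
Let $G = (\nabla\Psi)^{-t}$. Comparing principal symbols in the isometry property and in (\ref{inter}), we see that $P^tP$ is scalar and that
\[
\Gamma(\Psi(y), G\xi)P\xi = |\xi|^2P\xi.
\]
Near $x_0$, Lemma \ref{ellipsoid} applies with $M = PG^{-1}$ and $Q = G^{-t}G^{-1}$. It shows first that $M$ is symmetric. Then $Q$ is a multiple of $M^tM = M^2$, so $M$ is scalar. Hence $Q$ is scalar, that is, $\Psi$ is conformal. By Liouville's theorem $\Psi$ is a M\"obius transformation near $x_0$. It is the identity on an open set, and therefore it is the identity.

Now $P = M$ is a positive scalar, and the isometry property gives $P = \rho^{-1/2}$. By (\ref{momentum}), $\rho m = \nabla\rho^{1/2}$. Writing $\gamma = \rho^{-1/2}$, we have $W\varphi = \gamma^2\nabla(\varphi/\gamma)$, and
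\[
\int|\nabla\varphi|^2 dx = \int\gamma^2|\nabla(\varphi/\gamma)|^2 dx = \int\big(|\nabla\varphi|^2 + \gamma^{-1}(\Delta\gamma)\varphi^2\big)\, dx
\]
for all real $\varphi$ supported near $x_0$. Thus $\gamma$ is harmonic near $x_0$. As $\gamma = 1$ for $|x| \ge r$, we get $\gamma = 1$ and $W\varphi = \nabla\varphi$ near $x_0$.

This shows that $r = 0$. Hence (A1) holds, and Theorem \ref{iso} follows from Theorem \ref{main}.

\section*{Appendix: Ellipsoidal media and approximate controllability}

Here we prove the two auxiliary lemmas used above. The first concerns a single elasticity tensor, and it depends on the symmetry (\ref{swap}).

\begin{lemma}\label{ellipsoid}
Let $\Gamma$ be the Christoffel matrix of a constant medium. Suppose that for $\eta \ne 0$ its largest eigenvalue is simple and equals $\eta\cdot Q\eta$, with the eigenvector $M\eta$. Here $Q$ is a symmetric matrix and $M + M^t > 0$. Then $M$ is symmetric and commutes with $Q$. If $Q$ is a multiple of $M^2$, then $M$ is scalar.
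\end{lemma}
\begin{proof}
Let $\Pi$ be a plane invariant under $M$. We denote by $M_\Pi$ and $Q_\Pi$ the compressions of $M$ and $Q$ to $\Pi$. Let $J$ be a rotation of $\Pi$ by a right angle, and write $\eta\wedge b = J\eta\cdot b$. For $0 \neq \eta\in\Pi$, the quadratic form $b \mapsto (\eta\cdot Q\eta)|b|^2 - b\cdot\Gamma(\eta)b$ on $\Pi$ is nonnegative, and its kernel is spanned by $M\eta$. Thus
\begin{equation}\label{plane}
b\cdot\Gamma(\eta)b = (\eta\cdot Q\eta)|b|^2 - \beta\,(M\eta\wedge b)^2, \qquad \eta, b \in \Pi,
\end{equation}
with $\beta = \beta(\eta) > 0$. For each $b$, the last term is a quadratic polynomial in $\eta$. Taking two independent vectors $b$ shows that $\beta$ is constant.

Combining (\ref{plane}) with (\ref{swap}), and using $M\eta\wedge b - Mb\wedge\eta = (\tr M_\Pi)\,\eta\wedge b$, we obtain
\[
(\eta\cdot Q\eta)|b|^2 - (b\cdot Qb)|\eta|^2 = \beta (\tr M_\Pi)(\eta\wedge b)(M\eta\wedge b + Mb\wedge\eta).
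\]
Set $b = \eta + \epsilon J\eta$. The terms linear in $\epsilon$ give $J\eta\cdot Q\eta = \beta(\tr M_\Pi)\, J\eta\cdot M\eta$. Every vector of $\Pi$ is therefore an eigenvector of
\begin{equation}\label{scalar}
Q_\Pi - \beta(\tr M_\Pi)M_\Pi,
\end{equation}
so this matrix is scalar. As $\tr M_\Pi > 0$, the matrix $M_\Pi$ is symmetric.

A nonreal eigenvalue of $M$, a Jordan block, or a non-orthogonal pair of eigenvectors with different eigenvalues would each give an invariant plane on which $M$ is not symmetric. Hence $M$ is symmetric. Let $e_i$ be an orthonormal eigenbasis, with the eigenvalues $m_i>0$. Applying (\ref{scalar}) to the coordinate planes shows that $Q$ is diagonal in this basis, and that $Q_{ii} - Q_{jj} = \beta(m_i^2 - m_j^2)$, where $\beta$ depends on the plane. If $Q = \kappa M^2$ and $m_i \ne m_j$, then $\beta = \kappa$. Now (\ref{plane}) gives $e_j\cdot\Gamma(e_i)e_j = 0$, which contradicts the positivity of $C$.
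\end{proof}

\begin{lemma}\label{control}
Let $o \in \R^3$ and $\ell, \epsilon > 0$. Every $\varphi\in C_0^\infty(B(o,\ell))$ is a limit in $\dot H^1$ of finite sums of functions $e(t)g$ with $|t| \le \ell$ and $g\in C_0^\infty(B(o,\epsilon))$.
\end{lemma}
\begin{proof}
Let $\psi\in\dot H^1$ be orthogonal to all these functions. Then $e(t)\Delta\psi$ solves the scalar wave equation and vanishes on $(-\ell,\ell)\times B(o,\epsilon)$. By the Holmgren--John theorem \cite[Section 8.6]{Hormander}, it vanishes where $|t| + |x-o| < \ell$. Thus $\Delta\psi = 0$ in $B(o,\ell)$, and $\psi$ is orthogonal to $\varphi$.
\end{proof}

\end{document}
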